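\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ep}{\epsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde O}
\newcommand{\PPAD}{\textsf{PPAD}}
\newcommand{\PCP}{\textsf{PCP}}
\newcommand{\EOL}{\textsc{End-of-Line}}
\newcommand{\VI}{\textsc{PolyVI}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{A Fine-Grained Reduction from High-Accuracy\\ to Constant-Accuracy Nash Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

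\begin{document}
\maketitle

\begin{abstract}
We give an unconditional reduction from computing Nash equilibria to high accuracy to computing them to one fixed accuracy. For an absolute constant $\ep_0>0$, finding a $2^{-b}$-Nash equilibrium of an $n\times n$ game reduces to finding an $\ep_0$-Nash equilibrium of a 2-player game with $2^{\tO(\sqrt{nb})}$ actions. A PTAS for Nash equilibrium would therefore find inverse-polynomial equilibria in time $2^{\tO(\sqrt n)}$. Moreover, the Lipton--Markakis--Mehta algorithm \cite{LMM03} is essentially optimal at constant accuracy as soon as inverse-polynomial accuracy requires time $2^{n^{1-o(1)}}$. The lower bounds of \cite{Rub16,Gol26} assume ETH for \PPAD, a hypothesis about small circuits, and their reductions give no savings on dense games. The same method shows that a PTAS for two players would give subexponential algorithms for games with any fixed number of players, and for fixed points of polynomial maps of any fixed degree.
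\end{abstract}

\paragraph{Statement on AI Use.}
This paper was produced by an AI system, starting from \cite{Gol26}. Its proofs have not been checked by a human or by a proof assistant.

\section{Introduction}

Two enumeration algorithms give the standard upper bounds for Nash equilibrium in a 2-player game with $n$ actions per player. Enumerating supports finds an exact equilibrium in time $2^{O(n)}$. Enumerating sparse strategies finds an $\ep$-approximate one in time $n^{O((\log n)/\ep^2)}$ \cite{LMM03}. We know of no algorithm that reaches every inverse-polynomial accuracy in time $2^{n^{1-c}}$ for a constant $c>0$.

Rubinstein \cite{Rub16} showed that the second bound is essentially optimal for small constant $\ep$, which rules out a PTAS. Golowich \cite{Gol26} extended this to vanishing $\ep$, using in addition the \PCP{} for \PPAD{} conjecture, of which a proof has since been announced \cite{Ope26}. Both results assume \emph{ETH for \PPAD} \cite{BPR16}: that \EOL{} on Boolean circuits of total size $s$ requires time $2^{\widetilde\Omega(s)}$. This says that circuits with barely more gates than inputs already defeat everything but exhaustive search. It is not known to follow from the exponential hardness of Nash equilibrium itself, or from a standard cryptographic assumption.

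It is natural to ask whether a hypothesis about circuits is needed at all. \emph{Would a PTAS for Nash equilibrium speed up the computation of accurate equilibria?} The known reductions do not say so. They turn a circuit of size $s$ into a game with about $2^{\sqrt s}$ actions. A general $n\times n$ game has $n^2$ payoffs, so even a PTAS applied to the result would not beat support enumeration. Our first theorem answers the question positively.

\begin{theorem}[Accuracy reduction]\label{thm:main}
There is an absolute constant $\ep_0>0$ such that finding a $2^{-b}$-Nash equilibrium of an $n\times n$ game reduces to finding an $\ep_0$-Nash equilibrium of an $N\times N$ game, where
\[
\log N\le \sqrt{nb}\cdot\polylog(nb).
\]
The same holds for polymatrix games with $n$ actions in total.
\end{theorem}

All our reductions are deterministic, make a single call, and run in time polynomial in $N$ and the lengths of the input and of the equilibrium returned.

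\paragraph{More players and higher degree.} The target can remain a 2-player game, with the same $\ep_0$, when the source has more players. Let $\VI_d$ be the variational inequality on $[0,1]^n$ defined by a polynomial map of degree $d$ (Definition~\ref{def:vi}). It includes fixed points of polynomial self-maps of the cube, and first-order stationary points of polynomial minimization and min-max problems on the cube.

\begin{theorem}[Polynomial fixed points]\label{thm:degree}
For every fixed $d\ge1$, finding a $\delta$-solution of $\VI_d$ in $n$ variables reduces to finding an $\ep_0$-Nash equilibrium of an $N\times N$ game with
\[
\log N\le n^{d/(d+1)}\cdot\polylog(n/\delta).
\]
The same holds for finding a $\delta$-Nash equilibrium of a $(d+1)$-player game with $n$ actions per player.
\end{theorem}

Substituting these bounds on $N$ gives the following.

\begin{corollary}\label{cor:main}
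Suppose $\ep_0$-Nash equilibria of $N\times N$ games can be found in time $N^{O((\log N)^a)}$, where $0\le a<1$. Then for every fixed $k\ge2$, inverse-polynomial equilibria of $k$-player games with $n$ actions per player can be found in time $2^{\tO(n^{(1+a)(1-1/k)})}$. In particular:
\begin{enumerate}
\item A PTAS for two players gives time $2^{\tO(\sqrt n)}$ for two players and $2^{\tO(n^{1-1/k})}$ for $k$ players.
\item If inverse-polynomial equilibria of $n\times n$ games cannot be found in time $2^{n^{1-c}}$ for any $c>0$, then $\ep_0$-Nash equilibria cannot be found in time $N^{(\log N)^{1-c}}$ for any $c>0$.
\end{enumerate}
\end{corollary}

The hypothesis of the second item follows from the assumptions of \cite{Gol26}, by taking $\ep$ close to $n^{-1/2}$ there. We know of no converse. Thus the constant-accuracy lower bound would survive a refutation of ETH for \PPAD, provided dense games remained hard.

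Both theorems come from a statement about \EOL. In it only gates are counted, and each gate may take a sum over all earlier wires (Definition~\ref{def:circuit}).

\begin{theorem}[\EOL{} with unbounded fan-in]\label{thm:eol}
For every fixed $d\ge1$, \EOL{} for degree-$d$ sum circuits of size $m$ over an alphabet of size $W$ reduces to finding an $\ep_0$-Nash equilibrium of an $N\times N$ game with $\log N=O(m^{d/(d+1)}\log^4(mW))$.
\end{theorem}

Boolean circuits are a special case with $d=1$, so this contains Rubinstein's theorem. The proof uses no \PCP{} theorem. Its only external ingredient is the bivariate low-degree test of Polishchuk and Spielman \cite{PS94}.

\paragraph{What is not proved.} Theorem~\ref{thm:main} gives nontrivial savings up to accuracy $2^{-n^{1-c}}$, but not for exact equilibria, which can need $b\ge n$. The constant $\ep_0$ is very small. The target accuracy is constant, so we do not derive the $1/\ep^2$ dependence of \cite{Gol26} from the weaker hypothesis. Hardness from a standard cryptographic assumption remains open.

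\paragraph{Sketch of technical ideas.} A solution of a dense game is short, but the computation that checks it is long. We never store that computation. One player holds an encoded point, and the other is paid for exhibiting a violated constraint together with a proof of length $\tO(\sqrt n)$. The best response then searches over all constraints at no cost in space. Two further ingredients make this work for a total search problem. One is a path-following proof of the Poincar\'e--Miranda theorem that evaluates only $O(n)$ sums per step. The other is a simple game whose approximate equilibria occur only at the ends of a path.

\section{Preliminaries}

We write $[W]=\{0,\dots,W-1\}$. Constants in $O(\cdot)$ may depend on the degree $d$.

\subsection{Normal-form and Bayesian games}

Payoffs lie in $[0,1]$. A mixed profile is an \emph{$\ep$-Nash equilibrium} if no player gains more than $\ep$ by deviating. A \emph{degree-$d$ game} has $n$ actions, partitioned among the players. The payoff $u_i(x)$ of action $i$ is a polynomial of degree at most $d$, with coefficients in $[0,1]$, in the probabilities of the other players' actions. Bimatrix and polymatrix games have degree $1$, and $k$-player normal-form games have degree $k-1$.

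In a \emph{Bayesian game} with type set $\Omega$, Alice and Bob receive independent uniform types $\zeta,\eta\in\Omega$. Each then chooses a possibly random action, and payoffs depend on both types and both actions. A \emph{sample} of a player is a type together with the action chosen. Its \emph{regret} is the amount by which a best action for that type does better against the opponent's strategy. In a \emph{$\gamma$-equilibrium}, each player's sample has expected regret at most $\gamma$.

\subsection{The \VI{} problem}

\begin{definition}\label{def:vi}
An instance of $\VI_d$ consists of polynomials $G_1,\dots,G_n$ in $n$ variables, of degree at most $d$ and with coefficients in $[-1,1]$. A \emph{$\delta$-solution} is a point $\xi\in[0,1]^n$ such that for every $i$,
\[
\xi_i>0\ \Longrightarrow\ G_i(\xi)\ge-\delta,\qquad\qquad \xi_i<1\ \Longrightarrow\ G_i(\xi)\le\delta .
\]
\end{definition}

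\begin{lemma}\label{lem:game-vi}
Finding a $\delta$-Nash equilibrium of a degree-$d$ game with $n$ actions reduces in polynomial time to finding a $(\delta/n)^{O(1)}$-solution of $\VI_d$ in $n$ variables.
\end{lemma}

\subsection{Sum circuits and \EOL}

\begin{definition}\label{def:circuit}
A \emph{degree-$d$ sum circuit} of size $m$ is a sequence of $m$ wires $z_1,\dots,z_m$ with values in $[W]$. The first wires are inputs. Each remaining wire is a \emph{gate}. It names an earlier wire $y$, its \emph{control}, and has the value
\[
T\Big(\sum_{j_1,\dots,j_d} f_{j_1\dots j_d}(y,z_{j_1},\dots,z_{j_d})\Big),
\]
where the indices range over earlier wires. The functions $f_{j_1\dots j_d}:[W]^{d+1}\to[W]$ and $T:[m^dW]\to[W]$ are given by tables and may differ between gates.
\end{definition}

In particular, any function of two wires is a gate. An instance of \EOL{} consists of circuits $S,P:[W]^k\to[W]^k$ and a vertex $u_0$. There is an edge $u\to v$ when $u\ne v$, $S(u)=v$ and $P(v)=u$. The vertex $u_0$ has an outgoing edge and no incoming edge. A \emph{solution} is any other vertex with exactly one incident edge.

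\section{Technical Overview}

We describe the case $d=1$ at inverse-polynomial accuracy.

\paragraph{Why birthday repetition is insufficient.} By \cite{LMM03}, an approximate equilibrium of an $N\times N$ game need only carry about $\log^2N$ bits. Birthday repetition \cite{AIM14,BPR16} fills these bits with an encoded computation that can be checked locally. For a dense game that computation has length about $n^2$, although the point being checked has only $\tO(n)$ bits.

\paragraph{Our approach: certificates chosen by the opponent.} Arrange the point as a $K\times K$ matrix with $K=\tO(\sqrt n)$, and extend it to a bivariate polynomial. Alice plays a random row of the extension and Bob plays a random column. The Merlin--Arthur protocol of Aaronson and Wigderson \cite{AW09} lets Bob prove the exact value of any one sum over the entries. His proof is a polynomial of degree $\tO(K)$, and it is checked against Alice's single row. If the matrix is invalid, Bob's best response finds a constraint that fails and proves this. If it is valid, he proves what its neighbors on the path are.

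\paragraph{Following a line.} Suppose Alice's strategy is a distribution over points of a path. Bob picks the point around which it is most concentrated, and proposes Alice's next move. If her distribution is very concentrated, he proposes a step forward. If it is moderately concentrated, he proposes a step backward. Otherwise he proposes the start of the path. Alice wants to follow his proposal. These three rules admit no approximate equilibrium except at the end of a path (Lemma~\ref{lem:rules}). They are a discrete counterpart of the layers around the path in the Brouwer function of Hirsch, Papadimitriou and Vavasis \cite{HPV89}.

\paragraph{A line with few gates.} We also need to reduce the source game to \EOL{} with $O(n)$ gates. The usual Sperner labelling evaluates all $n$ coordinates of the map at all $n+1$ vertices of a simplex, which takes $n^2$ sums. We use a different path, in which the $l$-th coordinate is evaluated only along the $l$-th edge of the simplex.

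\section{Technical lemmas}

The following lemmas, and Lemma~\ref{lem:game-vi}, are proved in Appendix~\ref{app:proofs}. The first uses the Alth\"ofer gadget \cite{Alt94}, as in \cite{BPR16}.

\begin{lemma}[Removing types]\label{lem:types}
For every $\gamma>0$ there is an $\ep>0$ with the following property. Finding a $\gamma$-equilibrium of a Bayesian game with $q$ types and at most $A$ actions per player reduces to finding an $\ep$-Nash equilibrium of a 2-player game with $q2^qA$ actions per player.
\end{lemma}

\begin{lemma}[Decoding]\label{lem:decode}
Let $\Omega$ be a subset of a finite field, with $|\Omega|\ge10K$. Let $(\zeta,f)$ be a random pair, where $\zeta$ is uniform in $\Omega$ and $f$ is a polynomial of degree less than $K$. For $\eta\in\Omega$ and $h$ of degree less than $K$, call $(\eta,h)$ \emph{close} if $\Pr[f(\eta)\ne h(\zeta)]\le1/200$. Suppose at least $10K$ values of $\eta$ belong to a close pair. Then there is a polynomial $Q$, of degree less than $K$ in each of two variables, such that $\Pr[f\ne Q(\zeta,\cdot)]\le1/100$ and every close pair has $h=Q(\cdot,\eta)$.
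\end{lemma}

For the rest of the paper, fix the constants
\[
R=10^3,\qquad L=10R,\qquad r=10^{-3},\qquad \theta=1/(2R^2).
\]

\begin{lemma}[Three rules]\label{lem:rules}
Consider a finite directed graph with in- and out-degrees at most $1$ and no cycle shorter than $2L$. Let $x_0$ be a vertex with no predecessor. Write $y\pm j$ for the vertex $j$ steps after or before $y$, if it exists, and put $y-2:=x_0$ when $y\in\{x_0,x_0+1\}$. For a distribution $\mu$ on the vertices, let
\[
\lambda_\mu(y)=\E_{x\sim\mu}\min\{1,\dist(x,y)^2/R^2\},
\]
where $\dist$ is undirected distance. Define the following moves, with $y$ ranging over all vertices:
\begin{center}
\begin{tabular}{lll}
move & cost & target (if it exists)\\ \hline
forward from $y$ & $2\lambda_\mu(y)$ & $y+2$\\
backward from $y$ & $\lambda_\mu(y)+r$ & $y-2$\\
reset & $3r$ & $x_0$
\end{tabular}
\end{center}
Then some vertex in the support of $\mu$ is not the target of any move whose cost is within $\theta$ of the minimum.
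\end{lemma}

\section{From \EOL{} to constant-accuracy Nash equilibrium}

In this section we prove Theorem~\ref{thm:eol}.

\subsection{Certified graphs}

Let $\F$ be the field of prime order $p\ge K$, and let $H=[K]\subseteq\F$. A \emph{query} of degree $D$ is a tuple $\varphi=(\varphi_s)_{s\in H}$ of polynomials of total degree at most $D$ in $K$ variables. Its \emph{answer} on a matrix $z\in\F^{H\times H}$ with rows $z_s$ is $(\varphi_s(z_s))_{s\in H}$. For example, reading a column of $z$ is a query of degree $1$.

A \emph{certificate} consists of at most $c$ queries, a claimed answer to each, and a \emph{verdict}. It \emph{holds} at $z$ if all claimed answers are correct. The verdict is either ``reject'' or a pair $(\Delta^-,\Delta^+)$, each member of which is a matrix or the symbol $\bot$.

\begin{definition}\label{def:cert}
A \emph{certified graph} is a loopless directed graph on a set $V\subseteq\F^{H\times H}$ with in- and out-degrees at most $1$. It is presented by an edge $z_0\to z_1$, where $z_0$ has no predecessor, and by a list $\mathcal C$ of certificates with two properties.
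\begin{enumerate}
\item A matrix $z$ lies outside $V$ if and only if some rejecting certificate holds at $z$.
\item At every $z\in V$ some non-rejecting certificate holds. For each such certificate, the predecessor and successor of $z$ are $z+\Delta^-$ and $z+\Delta^+$, with $\bot$ marking a missing neighbor.
\end{enumerate}
A \emph{solution} is a vertex other than $z_0$ with exactly one incident edge.
\end{definition}

\begin{lemma}\label{lem:certify}
Let $B=\log(mW)$. \EOL{} for degree-$d$ sum circuits of size $m$ reduces to finding a solution of a certified graph with
\[
K=O(m^{d/(d+1)}B),\qquad c,\ D,\ \log p=O(B),\qquad |\mathcal C|\le p^{O(cK)}.
\]
Each query has $\poly(mW)$ monomials, and $p/(DK)$ may be required to exceed any fixed constant.
\end{lemma}

\begin{proof}
\emph{Changing one record at a time.} Build one circuit that on input $u$ computes $S(u)$, $P(u)$, and two flags saying whether $u$ has an incoming and an outgoing edge. Its size is $O(m)$, and we rename that size $m$. Let $Z_i(u)$ be the values of its first $i$ wires on input $u$, followed by $m-i$ blanks.

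Following Bennett \cite{Ben73}, replace each edge $u\to v$ by a path of $4m$ steps. A state on this path consists of two registers and a counter $\tau$, which counts steps modulo $4m$. Each step writes or erases one entry, and the registers pass through
\[
(Z_m(u),Z_0(v))\to(Z_m(u),Z_m(v))\to(Z_0(u),Z_m(v))\to(Z_m(v),Z_m(v))\to(Z_m(v),Z_0(v)).
\]
Entries are written from left to right and erased from right to left. An interior state determines its edge. So the new graph is a subdivision of the old one, with isolated vertices removed.

A state has $2m+1$ \emph{records}: the counter and the entries of the registers. A list of records is a state if and only if $\tau$ is in range and the following conditions hold.
\begin{itemize}
\item The entries that $\tau$ prescribes to be blank are blank, and the others lie in $[W]$.
\item Every nonblank gate entry has the value determined by the earlier entries of its register.
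\item In a register that $\tau$ prescribes to be full, the flag for the edge being traversed is set. For $\tau=0$, at least one flag is set.
\item Every nonblank input entry of the other register equals the corresponding entry of the full register. Depending on $\tau$, this is an output of $S$, an output of $P$, or an input.
\end{itemize}
Each condition, for a single entry, is checked by reading $O(1)$ records and evaluating at most one gate. The neighbors of a state differ from it in $\tau$ and one other record. Their existence, and the old and new values of these records, are found by reading $O(1)$ records and evaluating at most two gates.

\emph{Layout.} Write each record with $B'=O(B)$ bits. Let $t=\lceil(2m+1)^{1/(d+1)}\rceil$, and split the records into $t$ blocks of $t^d$ records, padding with zeros. The matrix has a row for each $d$-tuple of blocks, containing the bits of those blocks in order. It thus has $K=dB't^d$ columns, and we add zero rows to make it square. Let $V$ be the set of layouts of states. Being the layout of some list of records is a conjunction of conditions on at most two entries each: an entry is a bit, an entry is zero, or two entries are equal.

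A record is read with $B'$ column queries. To evaluate a gate, first read its control. Each term of the sum then depends on $d$ records, and we assign it to the row indexed by their blocks. The term is a multilinear polynomial of degree at most $D=dB'$ in that row, where we let it vanish on blank or illegal records. Summing the terms within each row defines one query. Choose a prime $p>m^dW$, large compared with $DK$, with $\log p=O(B)$. The answer to this query then determines the sum as an integer.

Every condition above, and the computation of the neighbors, is therefore a decision tree making $c=O(B)$ queries. A tree rejects if its condition fails or if it receives answers that cannot arise on $V$. Let $\mathcal C$ consist of all rejecting branches, together with the remaining branches of the tree for the neighbors. There are $\poly(m,K)$ trees, each with at most $p^{cK}$ branches, and both properties of Definition~\ref{def:cert} hold.
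\end{proof}

\subsection{The game}

Fix a certified graph and a small absolute constant $\gamma>0$, to be chosen at the end. Let $\Omega\subseteq\F$ have size $q=\lceil(D+1)K/\gamma\rceil$. We define a Bayesian game with type set $\Omega$.

\paragraph{Encodings and proofs.} For a matrix $z$, let $\hat z$ be the bivariate polynomial, of degree less than $K$ in each variable, that agrees with $z$ on $H\times H$. The map $z\mapsto\hat z$ is linear. From now on, the \emph{row} of $z$ at $\zeta$ means $\hat z(\zeta,\cdot)$, and its \emph{column} at $\eta$ means $\hat z(\cdot,\eta)$. Distinct matrices have equal rows for fewer than $K$ values of $\zeta$.

Let $(\mathcal L_s)_{s\in H}$ be the Lagrange basis on $H$. For a query $\varphi$ and a univariate polynomial $f$, put
\[
\hat\varphi(X,f)=\sum_{s\in H}\mathcal L_s(X)\,\varphi_s\big(f(0),\dots,f(K-1)\big).
\]
Then $\hat\varphi(X,\hat z(X,\cdot))$ is a polynomial in $X$ of degree less than $(D+1)K$, and its values on $H$ are the answer to $\varphi$ on $z$. A \emph{proof} of a certificate gives, for each query $\varphi$, a polynomial $g_\varphi$ of degree less than $(D+1)K$ whose values on $H$ are the claimed answer. We say $f$ \emph{passes at $\zeta$} if $g_\varphi(\zeta)=\hat\varphi(\zeta,f)$ for all these queries.

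If a certificate holds at $z$, it has an \emph{honest} proof that every row of $z$ passes. If it does not hold, then for any proof the row of $z$ at $\zeta$ passes for at most a $\gamma$ fraction of $\zeta\in\Omega$.

\paragraph{Positions.} A \emph{position} is a triple $(t,z,z')$, where $z\to z'$ is an edge and $t\in[L]$. Its successor is $(t+1,z,z')$ if $t<L-1$. If $t=L-1$, its successor is $(0,z',z'')$ when there is an edge $z'\to z''$. The graph of positions satisfies the hypotheses of Lemma~\ref{lem:rules}, with $x_0=(0,z_0,z_1)$.

For a vertex $a$ with neighbors $a^-\to a\to a^+$ and an integer $|i|<L$, write
\[
a[i]=(i,a,a^+)\ \text{ if } i\ge0,\qquad a[i]=(i+L,a^-,a)\ \text{ if } i<0,
\]
provided the required neighbor exists. Every position equals $a[\omega]$ for a vertex $a$ and an \emph{offset} $\omega\in I:=\{-L/2,\dots,L/2-1\}$.

Given $\omega$ and a triple with first entry $t$, let $j\in I$ be congruent to $t-\omega$ modulo $L$. Call the second entry of the triple \emph{relevant} if $\omega+j\ge0$, and the third entry otherwise. For positions $x$ and $a[\omega]$, the definitions give
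\begin{equation}\label{eq:window}
\dist(x,a[\omega])<R\iff |j|<R\text{ and the relevant entry of $x$ is $a$},
\end{equation}
and in that case the distance is $|j|$.

\paragraph{Construction of the actions.} An action of Alice is a triple $(t,f,f')$, where $t\in[L]$ and $f,f'$ have degree less than $K$. At type $\zeta$ it \emph{describes} the position $(t,z,z')$ if $f$ and $f'$ are the rows of $z$ and $z'$ at $\zeta$. Let $f_\omega\in\{f,f'\}$ denote its relevant entry for the offset $\omega$.

Bob has one \emph{reset} action. Each of his other actions consists of an offset $\omega$, a polynomial $h$ of degree less than $K$, a certificate with a proof, and a \emph{mode}. If the verdict is ``reject'', so is the mode. Otherwise the mode is \emph{forward} or \emph{backward}, and we require $\Delta^+\ne\bot$ if $\omega\ge0$ and $\Delta^-\ne\bot$ if $\omega<0$.

\paragraph{Payoffs.} The \emph{loss} of a non-reset action of Bob is
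\[
\ell=\begin{cases} j^2/R^2 &\text{if $|j|<R$, $f_\omega(\eta)=h(\zeta)$, and $f_\omega$ passes at $\zeta$,}\\ 1&\text{otherwise.}\end{cases}
\]
Bob minimizes his \emph{cost}. It is $2\ell$ in forward mode, $\ell+r$ in backward mode, $\ell-r$ in reject mode, and $3r$ for reset. An affine rescaling turns this into a payoff in $[0,1]$. We measure his regret in terms of cost.

Bob's action also determines a \emph{proposal} in $[L]\times\F^2$. In forward and backward mode, let $i=\omega+2$ and $i=\omega-2$ respectively. The proposal is
\[
\big(i,\ h(\zeta),\ h(\zeta)+\hat\Delta^+(\zeta,\eta)\big)\ \text{ if } i\ge0,\qquad
\big(i+L,\ h(\zeta)+\hat\Delta^-(\zeta,\eta),\ h(\zeta)\big)\ \text{ if } i<0.
\]
If the required $\Delta^\pm$ is $\bot$, and also for reject and reset, the proposal is $(0,\hat z_0(\zeta,\eta),\hat z_1(\zeta,\eta))$. Alice receives $1$ if $(t,f(\eta),f'(\eta))$ equals the proposal, and $0$ otherwise. We say that a sample of Bob \emph{proposes} the position $(t,z,z')$ if its proposal is $(t,\hat z(\zeta,\eta),\hat z'(\zeta,\eta))$ for every $\zeta$.

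\subsection{Enforcing equilibrium constraints}

Fix a $\gamma$-equilibrium. In this subsection and the next, $o(1)$ denotes a quantity bounded by a function of $\gamma$ alone that tends to $0$ with $\gamma$.

For each offset $\omega$, consider Alice's random pair $(\zeta,f_\omega)$. Call $\omega$ \emph{decoded} if the hypothesis of Lemma~\ref{lem:decode} holds for this pair, and write the resulting polynomial as $\hat a_\omega$. The matrix $a_\omega$ can be computed by listing the close pairs and interpolating $K$ of them. We will show that some $a_\omega$ is a solution. \emph{Assume for contradiction that none is.}

For any matrix $a$ and offset $\omega$, let $\lambda(a,\omega)$ be the expectation, over Alice's sample, of the quantity that equals $j^2/R^2$ if $|j|<R$ and $f_\omega$ is the row of $a$ at $\zeta$, and equals $1$ otherwise. Let
\[
\kappa(a,\omega,\eta)=\Pr\big[f_\omega\ne\hat a(\zeta,\cdot)\text{ and }f_\omega(\eta)=\hat a(\zeta,\eta)\big].
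\]
Distinct polynomials of degree less than $K$ agree at fewer than $K$ points, so $\E_\eta\,\kappa(a,\omega,\eta)\le\gamma$. Consider an action of Bob at type $\eta$ whose offset is $\omega$ and whose polynomial $h$ is the column of $a$ at $\eta$. Then
\begin{equation}\label{eq:loss}
\E[\ell]\ge\lambda(a,\omega)-\kappa(a,\omega,\eta),\qquad\text{and}\qquad \E[\ell]\le\lambda(a,\omega)\ \text{ if its proof is honest for $a$}.
\end{equation}

Call a sample of Bob, with type $\eta$, \emph{regular} if
\begin{itemize}
\item its regret is at most $\sqrt\gamma$;
\item $\kappa(a_\omega,\omega,\eta)\le\sqrt\gamma$ for every decoded $\omega$;
\item $\eta$ belongs to no close pair of an offset that is not decoded.
\end{itemize}
By Markov's inequality and a union bound, a sample is irregular with probability at most $(L+1)\sqrt\gamma+10L\gamma=o(1)$.

\begin{lemma}\label{lem:bob}
Consider a regular non-reset sample with offset $\omega$. Then $\omega$ is decoded, $h$ is the column of $a_\omega$ at $\eta$, and the certificate holds at $a_\omega$. In forward or backward mode, $y=a_\omega[\omega]$ is a position, and the sample proposes $y+2$ or $y-2$ respectively.
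\end{lemma}

\begin{proof}
Comparison with reset gives $\E[\ell]\le4r+\sqrt\gamma\le1/200$. So $(\eta,h)$ is close, and regularity implies that $\omega$ is decoded. By Lemma~\ref{lem:decode}, $h$ is the column of $a_\omega$. If the certificate failed at $a_\omega$, then $f_\omega$ would pass with probability at most $1/100+\gamma$, contradicting the bound on $\E[\ell]$.

Suppose the mode is forward or backward. By \eqref{eq:loss}, the expected cost is at least $\lambda(a_\omega,\omega)-\sqrt\gamma$. If $a_\omega\notin V$, an honest rejection with the same offset and column would cost at most $\lambda(a_\omega,\omega)-r$. The regret would then be at least $r-\sqrt\gamma>\sqrt\gamma$. Hence $a_\omega\in V$ and the verdict is correct. The restriction on Bob's actions ensures that $a_\omega[\omega]$ exists.

By linearity, the sample proposes $a_\omega[\omega\pm2]$ unless the required neighbor is missing. Since $a_\omega$ is not a solution, a neighbor can be missing only when $a_\omega=z_0$, the mode is backward and $\omega\in\{0,1\}$. In that case the sample proposes $x_0$, which is $y-2$ by our convention.
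\end{proof}

Let $\Pi$ consist of $x_0$ and the positions identified in Lemma~\ref{lem:bob}, so that $|\Pi|\le2L+1$. Every regular sample proposes a member of $\Pi$. Let $w(x)$ be the probability that Bob's sample is regular and that this member is $x$. Call $\zeta$ \emph{separating} if the matrices $a_\omega$ and the matrices occurring in $\Pi$ have distinct rows at $\zeta$ whenever they are distinct. There are $O(L)$ such matrices, so all but an $o(1)$ fraction of types are separating.

\begin{lemma}\label{lem:alice}
With probability $1-o(1)$, Alice's type is separating and her action describes a position $x\in\Pi$ with $w(x)>0$.
\end{lemma}

\begin{proof}
Fix a separating type. An action describes at most one member of $\Pi$. If it does not describe $x$, it matches a proposal of $x$ for fewer than $K$ values of $\eta$, an event of probability at most $\gamma$. So an action describing $x\in\Pi$ earns $w(x)\pm o(1)$, and an action describing no member of $\Pi$ earns $o(1)$. Since $\sum_x w(x)=1-o(1)$, the best action earns at least $1/(2L+1)-o(1)$. Every action with regret at most $\sqrt\gamma$ therefore describes some $x$ with $w(x)>0$. Markov's inequality completes the proof.
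\end{proof}

\subsection{Completing the proof of the reduction}

\begin{proof}[Proof of Theorem~\ref{thm:eol}]
Let $\mu$ be the distribution of the position that Alice describes, conditioned on the event of Lemma~\ref{lem:alice}.

For decoded $\omega$, the polynomial $f_\omega$ is the row of $a_\omega$ with probability at least $99/100$. With probability $1-o(1)$ it is the row, at a separating type, of a vertex occurring in $\Pi$. The two events intersect, so $a_\omega\in V$. By Lemma~\ref{lem:bob}, no regular sample is in reject mode.

Next we compare Bob's costs with those of Lemma~\ref{lem:rules}. For every position $y=a[\omega]$, equation \eqref{eq:window} gives $\lambda(a,\omega)\le\lambda_\mu(y)+o(1)$. By \eqref{eq:loss}, Bob can at every type play honestly from $y$, in either mode, and pay at most the cost in Lemma~\ref{lem:rules} plus $o(1)$.

Conversely, if $y=a_\omega[\omega]$, then \eqref{eq:window} and separation give $\lambda(a_\omega,\omega)\ge\lambda_\mu(y)-o(1)$. By \eqref{eq:loss}, a regular forward or backward sample pays at least the cost in Lemma~\ref{lem:rules} minus $o(1)$. Reset costs $3r$ in both settings. Thus every regular sample corresponds to a move whose cost is within $o(1)$ of the minimum, and it proposes the target of that move.

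By Lemma~\ref{lem:alice}, every position in the support of $\mu$ is proposed by a regular sample. For a sufficiently small absolute constant $\gamma$, this contradicts Lemma~\ref{lem:rules}. So some $a_\omega$ is a solution, and the certificates let us recognize it.

Alice has $Lp^{2K}$ actions, Bob has at most $|\mathcal C|\,p^{O(cDK)}$, and $q=O(DK)$. Lemma~\ref{lem:types} gives a normal-form game with $\log N=O(cDK\log p+\log|\mathcal C|)$. The required accuracy $\ep_0$ depends only on $\gamma$, and in particular not on $d$. With the parameters of Lemma~\ref{lem:certify}, $\log N=O(m^{d/(d+1)}\log^4(mW))$.
\end{proof}

\section{From high-accuracy equilibria to \EOL}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:degree}.

\subsection{The \EOL{} instance}

Fix an instance of $\VI_d$, and let $M=\lceil(d+1)(n+1)^d/\delta\rceil$. Round the coefficients of each $G_l$ to multiples of $1/M$, obtaining $\tilde G_l$. For $v\in\{0,\dots,M\}^n$, put
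\[
\chi_l(v)=\begin{cases}0&\text{if }v_l=0,\\ 1&\text{if }v_l=M,\\ \one[\tilde G_l(v/M)<0]&\text{otherwise.}\end{cases}
\]
It suffices to find a unit cube on whose corners every $\chi_l$ takes both values. Indeed, let $a$ be its lowest corner. Set $\xi_l=1$ if $a_l=M-1$, and $\xi_l=a_l/M$ otherwise. If $\xi_l<1$, then $\tilde G_l<0$ at some corner. If $\xi_l>0$, then $\tilde G_l\ge0$ at some corner. There are at most $(n+1)^d$ monomials, so $G_l(\xi)$ is within $(d+1)(n+1)^d/M\le\delta$ of the value of $\tilde G_l$ at each corner. Hence $\xi$ is a $\delta$-solution.

\paragraph{Nodes.} Add a coordinate numbered $0$, with values in $\{0,1\}$. On layer $1$ keep the functions $\chi_l$. On layer $0$ set $\chi_l(v)=\one[v_l\ge1]$. In both layers, $\chi_l$ is constant on each of the faces $v_l=0$ and $v_l=M$.

A \emph{staircase} is a sequence of points $v^0,\dots,v^{n+1}$ of this box with $v^h=v^{h-1}+e_{\pi(h)}$, where $\pi$ is an ordering of the directions $0,\dots,n$. A \emph{node} is a staircase with one marked step $f\in\{1,\dots,n+1\}$, such that for $l=1,\dots,n$, the $l$-th unmarked step changes $\chi_l$. Let $\beta\in\{\pm1\}$ be the product of these $n$ changes.

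Each node has two \emph{ports}. The right port has sign $\sgn(\pi)(-1)^f\beta$, and the left port has the opposite sign. We pair ports in two ways.

\paragraph{Squares.} Consider a left port with $f>1$ and put $g=f-1$, or a right port with $f<n+1$ and put $g=f$. Steps $g$ and $g+1$ are the marked step and the $g$-th unmarked step, in some order. They span a unit square.

Keep the rest of the staircase fixed. Each side of the square along which $\chi_g$ changes determines one such port. Namely, route the staircase through that side, mark its other step in the square, and take the port facing the chosen side. Now walk around the square, leaving its lowest corner in the direction of smaller index. The changes of $\chi_g$ alternate between rises and falls. Pair each rise with the next fall.

Whether the marked step comes first or second, the sign of the port is $\sgn(\pi)(-1)^g\beta$. The two routes through the square have opposite values of $\sgn(\pi)$, and the walk traverses them in opposite senses. So the sign of a port is a fixed multiple of the change of $\chi_g$ seen by the walk. Paired ports therefore have opposite signs.

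\paragraph{Shifts.} Consider a left port with $f=1$, whose marked step has direction $j$. Pair it with the right port of the node $v^1,\dots,v^{n+1},v^{n+1}+e_j$ with last step marked, provided this node fits in the box. The unmarked steps are unchanged, while $\sgn(\pi)$ and $(-1)^f$ are each multiplied by $(-1)^n$. The two nodes thus have right ports of equal sign, so the paired ports have opposite signs.

\medskip
Direct an edge from the positive port to the negative port of each pair. The resulting graph is loopless and has in- and out-degrees at most $1$.

\begin{lemma}\label{lem:ends}
This graph has one explicit endpoint. At every other endpoint, the unmarked steps lie in a unit cube of layer $1$ on which every $\chi_l$ takes both values.
\end{lemma}

\begin{proof}
A port is unpaired only when a shift, or the inverse of a shift, would leave the box. The unmarked steps then lie in a face on which the marked coordinate $j$ is extreme. For $j\ge1$ this is impossible, since $\chi_j$ is constant there. So $j=0$.

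If $f=1$, the unmarked steps lie in layer $1$ and give the required cube. If $f=n+1$, they lie in layer $0$. There the $l$-th step must raise coordinate $l$ from $0$ to $1$, which determines exactly one node.
\end{proof}

Reversing all edges if necessary, we make the explicit endpoint a source.

\subsection{Counting gates}

\begin{lemma}\label{lem:gates}
The successor and predecessor maps of this graph are computed by degree-$d$ sum circuits of size $O(n)$ with $W=\poly(n/\delta)$. For $d=1$, they are also computed by degree-$1$ sum circuits of size $m=O(n\log(n/\delta))$ with $W=\poly(m)$.
\end{lemma}

\begin{proof}
Encode a node by $f$, its first point $v^0=(a_0,\dots,a_n)$, and the step numbers $\sigma_j=\pi^{-1}(j)$. Both maps fix every string that does not encode a node. Take $W$ large enough that any constant number of the quantities below can be packed into one wire. A function of constantly many of them then costs $O(1)$ gates. Selecting one of many wires by index costs one gate, with the index as control.

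Coordinate $j$ of $v^h$ is $a_j+\one[\sigma_j\le h]$. For fixed $h$, this is a function of the packed wire $(a_j,\sigma_j)$. So for fixed $l$ and $h$, the integer $M^{d+1}\tilde G_l(v^h/M)$ is a sum of terms that each depend on at most $d$ wires. After the terms are shifted to be nonnegative, one gate computes its sign. Then $O(1)$ more gates compute $\chi_l(v^h)$.

The circuit evaluates $\chi_l$ at $v^{l-1},v^l,v^{l+1}$ for every $l$. These values show whether the $l$-th unmarked step changes $\chi_l$, and they determine $\beta$. The circuit repeats the evaluations for the (at most two) staircases obtained by exchanging the marked step with an adjacent step. This gives the values at the remaining corners of the squares.

For each $h$, one gate counts the indices $j$ with $\sigma_j=h$, which checks that $\sigma$ is a permutation. For each $j$, one gate with control $\sigma_j$ counts the indices $j'>j$ with $\sigma_{j'}<\sigma_j$. The parity of the total gives $\sgn(\pi)$. Finally, each pair $(a_j,\sigma_j)$ of a neighboring node is a function of the old pair and of constantly many values that are common to all $j$. All of this takes $O(n)$ gates.

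For the second claim, store each $a_j$ in binary, on $B_0=O(\log(n/\delta))$ wires. When $d=1$, the integer $M^2\tilde G_l(v^h/M)$ is a sum of $O(nB_0)$ terms. Each term has $O(B_0)$ bits and depends on one wire, either a bit of some $a_j$ or some $\sigma_j$. Shift the terms to be nonnegative. For each binary place, one gate counts the terms that have a $1$ in that place. Another $O(B_0)$ gates add these counts with carries and compare the result with the total shift. Range tests, increments and decrements also cost $O(B_0)$ gates per coordinate. Every wire now has range $\poly(nB_0)$, and there are $O(nB_0)$ gates.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:degree}]
Lemma~\ref{lem:ends} and the first part of Lemma~\ref{lem:gates} reduce $\VI_d$ to \EOL{} with $m=O(n)$ and $W=\poly(n/\delta)$. Theorem~\ref{thm:eol} then gives the first claim of Theorem~\ref{thm:degree}, and Lemma~\ref{lem:game-vi} gives the second.

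For Theorem~\ref{thm:main}, Lemma~\ref{lem:game-vi} produces an instance of $\VI_1$ with accuracy $2^{-O(b+\log n)}$. The second part of Lemma~\ref{lem:gates} gives $m=O(n(b+\log n))$ and $W=\poly(m)$. Theorem~\ref{thm:eol} yields $\log N=O(\sqrt m\log^4m)$.
\end{proof}

\appendix

\section{Related work}

\paragraph{Algorithms and hardness for Nash equilibria.} Inverse-polynomial approximation is \PPAD-complete \cite{DGP09,CDT09}. Polynomial time currently achieves accuracy about $0.30954$ for two players \cite{LL26}. Cryptographic hardness results for \PPAD, such as \cite{BPR15,CHK19}, incur polynomial overheads too large to imply ETH for \PPAD{} or to rule out a PTAS.

\paragraph{Fine-grained lower bounds.} Birthday repetition was introduced for free games in \cite{AIM14}, and applied to the search for an arbitrary equilibrium in \cite{BPR16}. The closest result to ours is Rubinstein's \cite{Rub16}, which also embeds an encoded \EOL{} path in a game. The reductions in \cite{BPR16,Rub16,Gol26} all start from instances whose description is about as short as their solution. For $k$-SAT, the sparsification lemma \cite{IPZ01} justifies such a restriction. We know of no analogue for dense games.

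\paragraph{Reductions between accuracies.} Deng, Li, Wang and Zhang \cite{DLWZ26} give an unconditional polynomial-time reduction from any constant accuracy to any other, with a number of players that grows as the source accuracy shrinks. Our target has two players and our source accuracy can be subconstant, at the price of a larger game.

\paragraph{Origins of the techniques.} The proofs that Bob supplies are the inner-product protocol of \cite{AW09}. That protocol was brought to fine-grained inapproximability in \cite{ARW17}. There and in \cite{KLM19}, an optimizing party also selects the Merlin message. Staircases are the simplices of Kuhn's triangulation \cite{Kuh60}, and the two-layer box is Merrill's device \cite{Mer72}. The product $\beta$ is the cup product of the coboundaries of the $\chi_l$, so our path makes constructive the classical cup-product proof of the Poincar\'e--Miranda theorem.

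\section{Proofs of the preliminary and technical lemmas}\label{app:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:game-vi}]
Assume $\delta\le1$, and let $U=(2n+1)^d$. On $[0,2]^n$, each $u_i$ takes values in $[0,U]$ and is $dU$-Lipschitz in $\ell_\infty$. Put $\Lambda=\lceil4dU(U+1)/\delta\rceil$. For an action $i$ of player $P$, define
\[
F_i(x)=u_i(x)-\Lambda(|x_P|-1),
\]
where $|x_P|$ is the sum of that player's coordinates. The polynomials $F_i(2\xi)/(2\Lambda+2^d)$ form an instance of $\VI_d$. A solution of accuracy $\delta/(4(2\Lambda+2^d))$ gives $x\in[0,2]^n$ such that $F_i(x)\ge-\delta/4$ when $x_i>0$, and $F_i(x)\le\delta/4$ when $x_i<2$.

If $x_P\ne0$, the first condition gives $|x_P|\le1+(U+1)/\Lambda<2$. So no coordinate equals $2$, and the second condition gives $|x_P|\ge1-1/\Lambda$ for every player. For actions $i,i'$ of one player with $x_i>0$, the two conditions give $u_i(x)\ge u_{i'}(x)-\delta/2$. Normalizing each $x_P$ moves every coordinate by at most $(U+1)/\Lambda$, and hence every payoff by at most $\delta/4$. The normalized profile is a $\delta$-Nash equilibrium.
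\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:types}]
Each player now chooses a type, an action, and a set $T\subseteq\Omega$. Let $\psi_T(\cdot)=\one[\cdot\in T]-|T|/q$, and let $\Lambda=\lceil13/\gamma\rceil$. Add $\Lambda(\psi_{T_A}(\eta)-\psi_{T_B}(\zeta))$ to Alice's payoff, and subtract it from Bob's. Payoffs lie in an interval of length $5\Lambda$. After rescaling to $[0,1]$, an equilibrium with $\ep=1/(5\Lambda^2)$ is a $(1/\Lambda)$-Nash equilibrium of the unscaled game.

Let $\nu$ be the total variation distance of Alice's type from uniform. Bob could change only his set, so $\Lambda\,\E\psi_{T_B}(\zeta)\ge\Lambda\nu-1/\Lambda$. Alice could resample only her type, uniformly, and gain at least $\Lambda\nu-1/\Lambda-1$. Hence $\nu\le3/\Lambda$. The same bound holds for Bob.

Define Bayesian strategies by conditioning on the type, arbitrarily for types of probability zero. Under the actual distribution of types, changing only the action gains at most $1/\Lambda$. Passing to uniform types changes any expected Bayesian payoff by at most $6/\Lambda$. So the expected regret is at most $13/\Lambda\le\gamma$.
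\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decode}]
We use the bivariate testing theorem \cite[Theorem~9]{PS94}, with grid side $10K$, degree $K-1$ and parameter $\delta=1/10$. (A corrected proof of the divisibility lemma behind it appears in \cite{BCIKS20}.) It states the following.

\begin{quote}
Let $X,Y$ be subsets of a field, each of size $10K$. Let $(f_\zeta)_{\zeta\in X}$ and $(h_\eta)_{\eta\in Y}$ be polynomials of degree less than $K$, with $f_\zeta(\eta)\ne h_\eta(\zeta)$ on less than a $1/100$ fraction of $X\times Y$. Then some $Q$ of degree less than $K$ in each variable satisfies $Q(\zeta,\eta)=f_\zeta(\eta)=h_\eta(\zeta)$ on all but a $1/50$ fraction of $X\times Y$.
\end{quote}

Choose close pairs $(\eta,h_\eta)$ for $\eta$ in a set $Y$ of size $10K$. Choose a uniformly random $X\subseteq\Omega$ of size $10K$, and draw each $f_\zeta$ from the distribution of $f$ given $\zeta$. The expected disagreement is at most $1/200$, so the theorem applies to some outcome and yields $Q$.

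For at least half of the $\eta\in Y$, the polynomials $h_\eta$ and $Q(\cdot,\eta)$ agree on at least $96\%$ of $X$, and are therefore equal. Call this set $Y'$, so that $|Y'|\ge5K$. If $f\ne Q(\zeta,\cdot)$, then $f(\eta)\ne h_\eta(\zeta)$ for more than $4/5$ of the $\eta\in Y'$. Hence $\Pr[f\ne Q(\zeta,\cdot)]\le\frac54\cdot\frac1{200}<\frac1{100}$.

Finally, any close pair $(\eta,h)$ has $h(\zeta)=Q(\zeta,\eta)$ for all but a $3/200$ fraction of $\zeta\in\Omega$. So $h=Q(\cdot,\eta)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rules}]
Suppose not. For each vertex in the support of $\mu$, fix a move with that target whose cost is within $\theta$ of the minimum. Call these moves \emph{used}. Call $y$ a \emph{center} if a forward or backward move from $y$ is used. Write $\lambda=\lambda_\mu$ and $\lambda^*=\min_y\lambda(y)$.

Comparing with other moves of the same kind, and with reset, every center satisfies
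\begin{equation}\label{eq:center}
\lambda(y)\le\lambda^*+\theta,\qquad\lambda(y)\le3r.
\end{equation}
By Markov's inequality, $\mu$ puts mass at least $0.7$ within distance $R/10$ of each center. Any two centers are therefore within distance $R/5$. If there is a center, the vertices within distance $3R$ of it form a directed path, which we identify with an interval of integers.

\emph{Case 1: reset is not used.} Every support point is within distance $2$ of a center. So the centers and the support lie in a subinterval of length at most $R/5+4$. On this subinterval,
\[
\lambda(y)=\big(\mathrm{Var}(\mu)+(y-\bar x)^2\big)/R^2,
\]
where $\bar x$ is the mean of $\mu$. Comparing with the integer nearest to $\bar x$, the first bound in \eqref{eq:center} gives $(y-\bar x)^2\le1/4+\theta R^2<1$ for every center $y$.

The support thus lies within distance $4$ of every center, and $\lambda(y)\le16/R^2$ there. From a center, moving backward costs $r-\lambda(y)>\theta$ more than moving forward. So all used moves are forward. Every support point then exceeds $\bar x+1$, which is impossible.

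\emph{Case 2: reset is used.} Comparing reset with backward moves gives $\lambda^*\ge2r-\theta$. Every forward move then costs at least $4r-2\theta>3r+\theta$, so none is used. Since $\lambda^*>0$, the distribution $\mu$ is not concentrated on $x_0$. Hence some used backward move has a target other than $x_0$. Let $y$ be the largest center of such a move.

Every support point other than $x_0$ is at most $y-2$. If $x_0$ lies in our interval, it is the left end, so it too is at most $y-2$. Replacing $y$ by $y-1$ therefore increases no term in the expectation defining $\lambda$. It decreases by at least $3/R^2$ each term with $2\le\dist(x,y)<R$, and these terms have mass at least $0.7$. So $\lambda(y-1)\le\lambda(y)-2/R^2$, contradicting \eqref{eq:center}.
\end{proof}

\end{document}
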